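# The first ℓ²-Betti number does not characterize Bernoulli cocycle superrigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the Bernoulli actions of a nonamenable group are cocycle superrigid exactly when its first ℓ²-Betti number vanishes. We disprove this both for Popa's class $\mathcal U_{\rm fin}$ of target groups and for countable target groups. The group $\langle a,b,t\mid [t,b]=[t,a^2ba]=1\rangle$ is ℓ²-acyclic, yet each of its free mixing actions has an $SU(2)$-valued cocycle that is not cohomologous to a homomorphism. We also give a hyperbolic counterexample, and a finitely generated counterexample for circle-valued cocycles. In the other direction, we give groups with arbitrarily large first ℓ²-Betti number whose Bernoulli actions are cocycle superrigid for all countable targets, and are W\*-superrigid.

## 1. Introduction

A probability measure preserving (p.m.p.) action of a countable group $\Gamma$ is *cocycle superrigid* for a class of Polish groups if every cocycle with values in one of these groups is cohomologous to a homomorphism. Popa's class $\mathcal U_{\rm fin}$ consists of the Polish groups that embed as closed subgroups of unitary groups of II₁ factors. It contains all countable groups and all compact metrizable groups. A *Bernoulli action* is a shift $\Gamma\curvearrowright (X_0,\mu_0)^\Gamma$, where $\mu_0$ is not a point mass.

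### Previous results

Bernoulli actions of $\Gamma$ are known to be $\mathcal U_{\rm fin}$-cocycle superrigid in the following cases:

- $\Gamma$ has an infinite normal subgroup with the relative property (T), or is the product of a nonamenable group and an infinite group (Popa [P1, P2]);
- the von Neumann algebra $L\Gamma$ is $L^2$-rigid (Peterson–Sinclair [PS]);
- $\Gamma$ is nonamenable and inner amenable (Tucker-Drob [TD]);
- $\Gamma$ is a lattice in the product of a nonamenable and a noncompact locally compact group (Bowen–Tucker-Drob [BT]).

Conversely, Peterson and Sinclair [PS] showed that $\beta_1^{(2)}(\Gamma)>0$ prevents superrigidity for the circle group $\mathbb T$. Ding [Di] proved $\mathbb T$-cocycle superrigidity for nonamenable exact groups that are not properly proximal, and deduced that exact groups with $\beta_1^{(2)}>0$ are properly proximal.

These results support the following conjecture. Ioana records it under Problem IV of his ICM address [I2], which concerns both countable and $\mathcal U_{\rm fin}$ targets. See also the introductions of [PS] and [BT]; the latter traces a version to Popa's problem list.

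> **Conjecture.** The Bernoulli actions of a nonamenable group $\Gamma$ are cocycle superrigid if and only if $\beta_1^{(2)}(\Gamma)=0$.

### New results

We show that the conjecture is false for both classes of targets. For $k\ge1$ put $W_i=a_i^2b_ia_i$ and
$$\Gamma_k=\big\langle a_1,b_1,\dots,a_k,b_k,t\ \big|\ [t,b_1]=\dots=[t,b_k]=[t,W_1\cdots W_k]=1\big\rangle .$$

**Theorem A.** *The group $\Gamma_1=\langle a,b,t\mid [t,b]=[t,a^2ba]=1\rangle$ is torsion-free and nonamenable, and all its ℓ²-Betti numbers vanish. Let $G$ be a nonabelian compact connected Lie group. Every free mixing p.m.p. action of $\Gamma_1$, in particular every Bernoulli action, has a $G$-valued cocycle that is not cohomologous to a homomorphism.*

*The same conclusion about cocycles holds for some torsion-free nonelementary hyperbolic group with $\beta_1^{(2)}=0$.*

Restricting to circle-valued cocycles, as in Ding's theorem, does not save the conjecture.

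**Theorem B.** *There is a finitely generated, exact, nonamenable group with $\beta_1^{(2)}=0$ all of whose Bernoulli actions have a $\mathbb T$-valued cocycle that is not cohomologous to a character.*

For countable targets, the opposite implication fails.

**Theorem C.** *For every $k\ge1$ we have $\beta_1^{(2)}(\Gamma_k)=k-1$. Every Bernoulli action of $\Gamma_k$ is cocycle superrigid for all countable target groups. It is also OE-superrigid and W\*-superrigid.*

The last sentence means that any free ergodic p.m.p. action, of any countable group, with an isomorphic orbit equivalence relation or an isomorphic crossed product is conjugate to the given action. To my knowledge, these are the first such Bernoulli actions of groups with $\beta_1^{(2)}>0$.

Peterson and Sinclair describe $L^2$-rigidity as the von Neumann algebraic analogue of $\beta_1^{(2)}=0$. They note that the only nonamenable groups known to fail it had $\beta_1^{(2)}>0$. Their theorem quoted above, together with Theorems A and C, gives the following.

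**Corollary D.** *The algebra $L\Gamma_1$ is not $L^2$-rigid, although $\Gamma_1$ is nonamenable and ℓ²-acyclic. The Bernoulli actions of $\Gamma_1$ are cocycle superrigid for countable targets but not for compact targets.*

We do not decide whether $\beta_1^{(2)}=0$ is sufficient for superrigidity with countable targets.

### Method

All our groups are amalgams $\Lambda*_JB$ in which cocycles that are trivial on $B$ correspond to solutions of equations on a tree. The first ℓ²-Betti number measures only the ℓ² solutions of the linearized equations.

In Theorem A the linearized operator is injective, but has $0$ in its spectrum. We use the commutator term of the equation to correct approximate solutions to exact ones. In Theorem B the correction is cheap because the equations need only hold modulo $1$. In Theorem C an entropy inequality shows that two distinct solutions cannot differ only on a small set.

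The variational principle in Section 4 is that of Borwein and Preiss [BP]. Section 7 uses the idea of stopping sets from the theory of low-density parity-check codes; see [ABS] for a related use of these codes in ergodic theory. I recall amalgams of the shape $F*_J(J\times\mathbb Z)$ from OpenAI's preprint on fixed price [O]. No result of that preprint is used.

## 2. Two preliminary lemmas

For a p.m.p. action $\Gamma\curvearrowright(X,\mu)$, write $(\sigma_gf)(x)=f(g^{-1}x)$. A cocycle with values in a Polish group $G$ is a map $w:\Gamma\to L^0(X,G)$ satisfying
$$w(gh)=w(g)\,\sigma_g(w(h)).$$
The cocycles cohomologous to $w$ are those of the form $g\mapsto\phi^{-1}w(g)\sigma_g(\phi)$ with $\phi\in L^0(X,G)$.

The cocycle identity says that $g\mapsto (w(g),g)$ is a homomorphism into $L^0(X,G)\rtimes\Gamma$. Hence cocycles can be defined by generators and relations. In particular, if $\Gamma=\Lambda*_JB$, then a cocycle of $\Lambda$ that is trivial on $J$ extends uniquely to a cocycle of $\Gamma$ that is trivial on $B$. The same holds for cocycles into any $\Gamma$-module.

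**Lemma 2.1.** *Suppose that $B<\Gamma$ acts weakly mixingly on $X$ and that $w$ is trivial on $B$. If $w$ is cohomologous to a homomorphism, then every function $w(g)$ is essentially constant.*

*Proof.* Write $w(g)=\phi^{-1}\rho(g)\sigma_g(\phi)$ with $\rho$ a homomorphism. For $b\in B$ we have $\sigma_b(\phi)=\rho(b)^{-1}\phi$. So $\phi(x)^{-1}\phi(y)$ is invariant under the diagonal action of $B$, and is therefore essentially constant. By Fubini's theorem, $\phi$ is essentially constant. ∎

We use two facts from [PT, Theorem 2.2 and Corollary 2.4]. First, $\beta_1^{(2)}(\Gamma)=\dim_{L\Gamma}H^1(\Gamma,\ell^2\Gamma)$. Second, for nonamenable $\Gamma$ this number vanishes if and only if $H^1(\Gamma,\ell^2\Gamma)=0$. We also use that $\beta_1^{(2)}(B_0\times\mathbb Z)=0$ for every countable group $B_0$ [CG].

**Lemma 2.2.** *Let $B<\Gamma$ be nonamenable with $\beta_1^{(2)}(B)=0$. Then $H^1(\Gamma,\ell^2\Gamma)$ is isomorphic, as an $L\Gamma$-module, to the space of cocycles $\Gamma\to\ell^2\Gamma$ that vanish on $B$.*

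*Proof.* Let $f:\Gamma\to\ell^2\Gamma$ be a cocycle. As a representation of $B$, the space $\ell^2\Gamma$ is a direct sum of copies of $\ell^2B$. The $j$-th component of $f|_B$ is the coboundary of some $\xi_j\in\ell^2B$.

By nonamenability, there are a finite set $S\subset B$ and a constant $C$ such that $\|\xi\|^2\le C\sum_{s\in S}\|s\xi-\xi\|^2$ for all $\xi\in\ell^2B$. Hence
$$\sum_j\|\xi_j\|^2\le C\sum_{s\in S}\|f(s)\|^2<\infty .$$
Subtracting the coboundary of $\bigoplus_j\xi_j$ makes $f$ vanish on $B$. Finally, a coboundary that vanishes on the infinite group $B$ is zero. ∎

## 3. The groups and their ℓ²-Betti numbers

### The tree

Let $\mathbb F_2=\langle a,b\rangle$ be free, and put
$$p_0=1,\qquad p_1=a,\qquad p_2=a^2b .$$
Form a bipartite graph $\mathcal T$ on two copies of $\mathbb F_2$, whose elements we call *checks* and *variables*. The check $c$ is joined to the three variables $c_i=cp_i$, for $i=0,1,2$.

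Contracting the edges with $i=0$ gives the Cayley graph of $\mathbb F_2$ for the free basis $p_1,p_2$. So $\mathcal T$ is the 3-regular tree. For a function $\zeta$ on the variables, put
$$D\zeta(c)=\zeta(c_0)+\zeta(c_1)+\zeta(c_2).$$

**Lemma 3.1.** *The operator $1+a+a^2b$ is injective on $\ell^2\mathbb F_2$.*

*Proof.* After the substitution $g\mapsto g^{-1}$, this operator becomes $D$. Suppose $D\zeta=0$ and $\zeta\neq0$. Root $\mathcal T$ at a variable where $\zeta$ is nonzero.

At each check, the values at the two children sum to minus the value at the parent. Their squared moduli therefore sum to at least half the squared modulus at the parent. Each variable has at least two child checks. Hence the sum of $|\zeta|^2$ over successive generations of variables is nondecreasing, and $\zeta\notin\ell^2$. ∎

### The amalgams

Let $F$ be free on $a_1,b_1,\dots,a_k,b_k$. Put $W=W_1\cdots W_k$ and $J=\langle b_1,\dots,b_k,W\rangle$. These $k+1$ generators are linearly independent in the abelianization of $F$, so they form a free basis of $J$. We have
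$$\Gamma_k=F*_J(J\times\mathbb Z).$$
Put $g_i=W_1\cdots W_{i-1}$, with $g_1=1$. The three occurrences of $a_i$ in $W$ are preceded by the words
$$p_{i,0}=g_i,\qquad p_{i,1}=g_ia_i,\qquad p_{i,2}=g_ia_i^2b_i. \tag{3.1}$$

**Proposition 3.2.** *Let $B$ be a countable group containing $J$, with $\beta_1^{(2)}(B)=0$. Then $\Gamma=F*_JB$ has $\beta_1^{(2)}(\Gamma)=k-1$.*

*Proof.* The group $B$ is nonamenable because it contains $J$. Evaluation at $a_1,\dots,a_k$ identifies the cocycles $\Gamma\to\ell^2\Gamma$ that vanish on $B$ with the kernel of
$$(\ell^2\Gamma)^k\to\ell^2\Gamma,\qquad (\xi_i)_i\mapsto\sum_i g_i(1+a_i+a_i^2b_i)\xi_i .$$
By Lemma 3.1 and decomposition into cosets, $1+a_1+a_1^2b_1$ is injective on $\ell^2\Gamma$. Since $L\Gamma$ is a finite von Neumann algebra, this operator has dense range. The kernel above therefore has dimension $k-1$. Now apply Lemma 2.2. ∎

The group $\Gamma_k$ is an HNN extension of $F$ over the free group $J$, so it is torsion-free and its presentation complex is aspherical. For $k=1$ this 2-complex has Euler characteristic $1-3+2=0$. Since $\beta_0^{(2)}(\Gamma_1)=\beta_1^{(2)}(\Gamma_1)=0$, all ℓ²-Betti numbers of $\Gamma_1$ vanish.

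## 4. A stability theorem for an equation in SU(2)

Identify $SU(2)$ with the unit quaternions, equipped with the bi-invariant spherical distance $d$. Identify $\mathbb R^3$ with the imaginary quaternions. Then $[y,z]=2\,y\times z$, and conjugation gives the double cover $\operatorname{Ad}:SU(2)\to SO(3)$.

The exponential map $\mathbb R^3\to SU(2)$ is 1-Lipschitz. Indeed, its derivative at $y$ has singular values $1$ and $\big|\sin|y|\big|/|y|$.

Fix a free p.m.p. action $\mathbb F_2\curvearrowright(X,\mu)$. Give $\mathcal U=L^0(X,SU(2))$ the metric $\|u-v\|_2$, for which it is complete and bounded. Define
$$\Phi(u)=u\,\sigma_{p_1}(u)\,\sigma_{p_2}(u),\qquad E(u)=\int_X d(\Phi(u),1)^2\,d\mu .$$
The function $E$ is continuous on $\mathcal U$.

**Theorem 4.1.** *For every $u\in\mathcal U$ there is $u'\in\mathcal U$ with $\Phi(u')=1$ and $\|u-u'\|_2\le45\,E(u)^{1/6}$.*

The proof shows that whenever $E(u)>0$, the second variation of $E$ has a sufficiently negative direction. We first construct such directions on the tree.

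### An inequality on the tree

Fix $0<\delta\le\frac12$ and put $\lambda=1-\delta$. Root $\mathcal T$ at a check $o$. Its three neighbours are the variables of generation $0$. Every variable has two child checks. Every check $c\ne o$ has a parent variable $\hat c$ and two child variables $c^+,c^-$, which we name as follows:
$$(c_0,c_1,c_2)=(\hat c,c^+,c^-),\quad (c^-,\hat c,c^+),\quad\text{or}\quad(c^+,c^-,\hat c),$$
according to the position of the parent.

Define a real function $\xi$ on the variables. In generation $0$ it takes the values $2^{-1/2},-2^{-1/2},0$, and then
$$\xi(c^\pm)=-\tfrac\lambda2\,\xi(\hat c).$$
The sum of $\xi^2$ over generation $n$ is $\lambda^{2n}$. Also $D\xi(o)=0$, and $D\xi(c)=\delta\,\xi(\hat c)$ for $c\ne o$. Thus
$$\|\xi\|^2=\frac1{1-\lambda^2},\qquad \|D\xi\|^2=2\delta^2\|\xi\|^2,\qquad \sum_{c\ne o}\xi(\hat c)^2=2\|\xi\|^2\ge\frac1\delta. \tag{4.1}$$

**Lemma 4.2.** *Let $r$ be a bounded $\mathbb R^3$-valued function on the checks. Suppose that every square-summable $\mathbb R^3$-valued function $\zeta$ on the variables satisfies*
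$$\|D\zeta\|^2+2\sum_c\Big\langle r(c),\sum_{i<j}\zeta(c_i)\times\zeta(c_j)\Big\rangle+\delta^2\|\zeta\|^2\ge0. \tag{4.2}$$
*Then $\sum_{c\ne o}\xi(\hat c)^2|r(c)|^2\le96\,\delta^2$.*

*Proof.* Let $e_1,e_2,e_3$ be a positively oriented orthonormal basis of $\mathbb R^3$. Put
$$h(c)=\langle r(c),e_3\rangle,\qquad A=\sum_{c\ne o}\xi(\hat c)^2h(c)^2<\infty,\qquad K=\frac1{8\delta}.$$
Define $\eta$ to be zero in generation $0$, and then
$$\eta(c^\pm)=-\tfrac\lambda2\,\eta(\hat c)\mp K\,\xi(\hat c)h(c).$$

Let $Y_n$ be the sum of $\eta^2$ over generation $n$. Let $A_n$ be the part of $A$ coming from checks whose parent lies in generation $n$. The cross terms cancel between siblings, so
$$Y_{n+1}=\lambda^2Y_n+2K^2A_n .$$
Summing this recursion gives $\|\eta\|^2=2K^2A/(1-\lambda^2)$.

We test (4.2) with $\zeta=\xi e_1+\eta e_2$. We have $D\zeta(o)=0$ and $D\zeta(c)=\delta\,\zeta(\hat c)$ for $c\ne o$. Since $1-\lambda^2\ge3\delta/2$,
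$$\|D\zeta\|^2+\delta^2\|\zeta\|^2=3\delta^2\,\frac{1+2K^2A}{1-\lambda^2}\le2\delta(1+2K^2A)=2\delta+\tfrac12KA. \tag{4.3}$$

It remains to compute the cross products. They vanish at $o$, where the three vectors are parallel. At a check $c\ne o$, the values of $\zeta$ at $\hat c$ and $c^\pm$ are $y$ and $-\frac\lambda2y\pm z$, where
$$y=\zeta(\hat c),\qquad z=-K\xi(\hat c)h(c)e_2 .$$
Expanding gives
$$\sum_{i<j}\zeta(c_i)\times\zeta(c_j)=\kappa_c\;y\times z=-\kappa_cK\,\xi(\hat c)^2h(c)\,e_3 .$$
Here $\kappa_c=\lambda$ if the parent is $c_0$ or $c_2$, and $\kappa_c=2-\lambda$ if the parent is $c_1$.

In every case $2\kappa_c\ge1$, so the middle term of (4.2) is at most $-KA$. With (4.3) this gives $KA\le4\delta$, that is, $A\le32\delta^2$. Add the three inequalities obtained by permuting $e_1,e_2,e_3$ cyclically. ∎

### One correction step

**Proposition 4.3.** *For $u\in\mathcal U$ and $0<\delta\le\frac12$ there is $v\in\mathcal U$ with*
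$$\|u-v\|_2^2\le 2E(u)/\delta^2\qquad\text{and}\qquad E(v)\le96\,\delta^3 .$$

*Proof.* **Step 1: a penalized minimizer.** Put $v_0=u$ and $\Psi_0=E+\frac12\delta^2\|\cdot-v_0\|_2^2$. For $j\ge1$ choose $v_j\in\mathcal U$ with
$$\Psi_{j-1}(v_j)\le\min\big\{\Psi_{j-1}(v_{j-1}),\ \inf\Psi_{j-1}+8^{-j}\big\},$$
and put $\Psi_j=\Psi_{j-1}+2^{-j-1}\delta^2\|\cdot-v_j\|_2^2$. Then
$$\Psi_j(v_{j+1})\le\Psi_j(v_j)=\Psi_{j-1}(v_j)\le\Psi_{j-1}(v_{j+1})+8^{-j}.$$
Hence $2^{-j-1}\delta^2\|v_{j+1}-v_j\|_2^2\le8^{-j}$, so $v_j$ converges to some $v\in\mathcal U$.

The functions $\Psi_j$ converge uniformly to the continuous function
$$\Psi=E+\delta^2\sum_{j\ge0}2^{-j-1}\|\cdot-v_j\|_2^2 .$$
Therefore $v$ minimizes $\Psi$, and $\Psi(v)\le\Psi_0(v_0)=E(u)$. This proves the first inequality.

**Step 2: the second variation.** Choose a measurable map $r:X\to\mathbb R^3$ with $\Phi(v)=e^r$ and $|r|=d(\Phi(v),1)\le\pi$. Then $E(v)=\|r\|_2^2$. Define $SO(3)$-valued functions
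$$R_0=1,\qquad R_1=\operatorname{Ad}(v),\qquad R_2=\operatorname{Ad}\big(v\,\sigma_{p_1}(v)\big).$$
Let $z:X\to\mathbb R^3$ be bounded and measurable, and put $Z_i=R_i\,\sigma_{p_i}(z)$. For small real $s$,
$$\Phi(e^{sz}v)=e^{sZ_0}e^{sZ_1}e^{sZ_2}e^r=e^{L_s}e^r .$$
By the Baker–Campbell–Hausdorff formula,
$$L_s=s\sum_iZ_i+s^2\sum_{i<j}Z_i\times Z_j+O(|s|^3)$$
uniformly on $X$. Since the exponential map is 1-Lipschitz,
$$d(e^{L_s}e^r,1)=d(e^r,e^{-L_s})\le|r+L_s| .$$
Squaring, integrating, and adding the inequalities for $s$ and $-s$, we obtain
$$E(e^{sz}v)+E(e^{-sz}v)-2E(v)\le2s^2Q(z)+O(|s|^3),$$
where
$$Q(z)=\int_X\Big(\Big|\sum_iZ_i\Big|^2+2\Big\langle r,\sum_{i<j}Z_i\times Z_j\Big\rangle\Big)\,d\mu .$$
For the penalty terms we have, pointwise on $X$,
$$|e^{sz}v-v_j|^2+|e^{-sz}v-v_j|^2-2|v-v_j|^2=4\big(1-\cos(s|z|)\big)\langle v,v_j\rangle\le2s^2|z|^2 .$$
Since $v$ minimizes $\Psi$, letting $s\to0$ gives
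$$Q(z)+\delta^2\|z\|_2^2\ge0. \tag{4.4}$$

**Step 3: passing to single orbits.** For $x\in X$ and a square-summable $\mathbb R^3$-valued function $\zeta$ on the variables, put $\zeta_{c,i}=R_i(c^{-1}x)\,\zeta(c_i)$ and
$$Q_x(\zeta)=\sum_c\Big(\Big|\sum_i\zeta_{c,i}\Big|^2+2\Big\langle r(c^{-1}x),\sum_{i<j}\zeta_{c,i}\times\zeta_{c,j}\Big\rangle\Big).$$
This is a bounded quadratic form in $\zeta$.

Fix a finitely supported $\zeta$. Let $S\subset\mathbb F_2$ consist of the elements $c_0=c,\ c_1,\ c_2$ for all checks $c$ adjacent to its support. Suppose that $U\subset X$ has pairwise disjoint translates $g^{-1}U$, $g\in S$. Define $z(g^{-1}x)=\zeta(g)$ for $x\in U$ and $g\in S$, and put $z=0$ elsewhere. We have $\sigma_{p_i}(z)(c^{-1}x)=z(c_i^{-1}x)$, so (4.4) reads
$$\int_U\big(Q_x(\zeta)+\delta^2\|\zeta\|^2\big)\,d\mu(x)\ge0 .$$
By freeness, every set of positive measure contains such a set $U$ of positive measure. So the integrand is nonnegative almost everywhere. Using a countable dense family of finitely supported $\zeta$, we conclude that for almost every $x$,
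$$Q_x(\zeta)+\delta^2\|\zeta\|^2\ge0\quad\text{for all square-summable }\zeta. \tag{4.5}$$

**Step 4: removing the rotations.** Fix such an $x$. Since $\mathcal T$ is a tree, we can work outwards from $o$ and choose $O_c\in SO(3)$ for each check and $O'_g\in SO(3)$ for each variable so that
$$O_c\,R_i(c^{-1}x)=O'_{c_i}$$
on every edge. Rotations preserve inner products and cross products. The substitution $\zeta'(g)=O'_g\zeta(g)$ therefore turns (4.5) into (4.2), for the function $c\mapsto O_c\,r(c^{-1}x)$. Lemma 4.2 gives
$$\sum_{c\ne o}\xi(\hat c)^2\,|r(c^{-1}x)|^2\le96\,\delta^2 .$$
The chosen rotations do not appear in this inequality, and $\xi$ does not depend on $x$. Integrating over $X$ and using (4.1) gives $E(v)/\delta\le96\,\delta^2$. ∎

### Proof of Theorem 4.1

We may assume $E(u)>0$. Put $\delta_0=(E(u)/96)^{1/3}$ and $\delta_n=2^{-n}\delta_0$. Since $E(u)\le\pi^2$, we have $\delta_0\le\frac12$.

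Start with $u_0=u$, and obtain $u_{n+1}$ from $u_n$ by Proposition 4.3 with parameter $\delta_{n+1}$. Then
$$E(u_n)\le96\,\delta_n^3,\qquad\|u_{n+1}-u_n\|_2^2\le768\,\delta_n .$$
So $u_n$ converges to some $u'$ with $E(u')=0$, and
$$\|u-u'\|_2\le\frac{\sqrt{768\,\delta_0}}{1-2^{-1/2}}\le45\,E(u)^{1/6}.\qquad∎$$

## 5. Proof of Theorem A

**Proposition 5.1.** *For every free p.m.p. action of $\mathbb F_2$ there is $u\in\mathcal U$ such that $\Phi(u)=1$ and $\operatorname{Ad}(u)$ is not essentially constant.*

*Proof.* First consider the Bernoulli action generated by independent standard Gaussian variables $(\gamma_g)_{g\in\mathbb F_2}$, with $\sigma_h\gamma_g=\gamma_{hg}$. For the function $\xi$ in (4.1), put
$$\vartheta=\|\xi\|^{-1}\sum_g\xi(g)\,\gamma_{g^{-1}} .$$
This is a standard Gaussian variable, and
$$\sum_i\sigma_{p_i}(\vartheta)=\|\xi\|^{-1}\sum_cD\xi(c)\,\gamma_{c^{-1}}$$
has variance $2\delta^2$. So the quaternion-valued function $e^{\vartheta\mathbf i}$ satisfies $E(e^{\vartheta\mathbf i})\le2\delta^2$. Its image under $\operatorname{Ad}$ is the rotation through the angle $2\vartheta$ about $\mathbf i$, which has mean
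$$M=\operatorname{diag}(1,e^{-2},e^{-2}).$$

Now let $X$ be any free p.m.p. action. By the Abért–Weiss theorem [AW], it weakly contains every Bernoulli action. That is, the joint law of finitely many translates of a finite-valued function on a Bernoulli space can be approximated arbitrarily well by the corresponding law for a function on $X$ with the same finite set of values.

Apply this to finite-valued approximations of $e^{\vartheta\mathbf i}$, and let $\delta\to0$. We obtain $u_n\in L^0(X,SU(2))$ with
$$E(u_n)\to0,\qquad\int\operatorname{Ad}(u_n)\,d\mu\to M .$$
Theorem 4.1 gives exact solutions $u_n'$ with $\|u_n'-u_n\|_2\to0$. Since $M\notin SO(3)$, the function $\operatorname{Ad}(u_n')$ is nonconstant for large $n$. ∎

Now take $k=1$, so that $F=\mathbb F_2$ and $J=\langle b,a^2ba\rangle$. Let $\Gamma=F*_JB$ be as in Proposition 3.2, so that $\beta_1^{(2)}(\Gamma)=0$.

Let $\Gamma\curvearrowright X$ be free and mixing, and choose $u$ by Proposition 5.1. Define a cocycle of $F$ by $w(a)=u$ and $w(b)=1$. Then
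$$w(a^2ba)=u\,\sigma_a(u)\,\sigma_{a^2b}(u)=1 .$$
Thus $w$ is trivial on $J$, and it extends to a cocycle of $\Gamma$ that is trivial on $B$.

For every nonabelian compact connected Lie group $G$ there is a homomorphism $\iota:SU(2)\to G$ with kernel contained in $\{\pm1\}$. The function $\iota\circ w(a)$ is nonconstant. By Lemma 2.1, $\iota\circ w$ is not cohomologous to a homomorphism.

Taking $B=J\times\mathbb Z$ proves the assertion about $\Gamma_1$. Its other properties were established in Section 3.

For the hyperbolic example, let $B$ be a torsion-free cocompact lattice in $Sp(2,1)$. It is hyperbolic and has property (T), so $\beta_1^{(2)}(B)=0$. Every torsion-free nonelementary hyperbolic group contains a malnormal quasiconvex free subgroup of rank two [Ka]. Identify $J$ with such a subgroup of $B$.

An amalgam of two hyperbolic groups over a subgroup that is quasiconvex in both and malnormal in one is hyperbolic [KM]. Hence $F*_JB$ is hyperbolic. It is torsion-free and nonelementary because $F$ and $B$ are. ∎

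## 6. Circle-valued cocycles: proof of Theorem B

### The group

For $n\ge1$, put $m_n=2^{4n+14}+1$ and
$$\Lambda_n=\big\langle s_{n,1},\dots,s_{n,m_n}\ \big|\ (s_{n,1}\cdots s_{n,m_n})^{2^n}=1\big\rangle .$$
Write $h_{n,i}=s_{n,1}\cdots s_{n,i}$, with $h_{n,0}=1$. Then $\Lambda_n$ is the free product of the free group on $h_{n,1},\dots,h_{n,m_n-1}$ and the cyclic group $C_n=\langle h_{n,m_n}\rangle$ of order $2^n$.

Let $\Lambda$ be the free product of all the $\Lambda_n$, and let $S$ be the set of all the generators $s_{n,i}$. In this section put
$$J=\langle s^{-1}s' : s,s'\in S\rangle .$$
Embed $\Lambda$ in a two-generator group $B_0$ by the Higman–Neumann–Neumann construction, in which $B_0$ is an HNN extension of $\Lambda*\mathbb F_2$. Put
$$B=B_0\times\mathbb Z,\qquad\Gamma=\Lambda*_JB .$$

The group $\Gamma$ is generated by $B$ and one element of $S$, so it is finitely generated. It is nonamenable. It is exact because exactness is preserved by increasing unions, direct products, amalgams and HNN extensions; see [BO, Dy].

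Define
$$P_n=\Big(\sum_{c\in C_n}c\Big)\Big(\sum_{i=0}^{m_n-1}h_{n,i}\Big)\in\mathbb Z\Lambda_n .$$
Let $V$ be any $\Gamma$-module. A cocycle $\Lambda\to V$ vanishes on $J$ exactly when it takes the same value $f$ on all of $S$. The $n$-th defining relation then says that $P_nf=0$. So we have a bijection
$$\{\text{cocycles }\Gamma\to V\text{ vanishing on }B\}\ \longleftrightarrow\ \{f\in V:P_nf=0\text{ for all }n\}. \tag{6.1}$$
We will show that the right side is zero for $V=\ell^2\Gamma$, and contains a nonconstant function for $V=L^0(X,\mathbb R/\mathbb Z)$.

### Operator estimates

We work in $L\Gamma$, with its trace $\tau$. Let $e_n=2^{-n}\sum_{c\in C_n}c$. This is a projection of trace $2^{-n}$, and $e_nP_n=P_n$.

**Lemma 6.1.** $P_nP_n^*\ge\frac14(m_n-1)\,e_n$.

*Proof.* It suffices to check this on $\ell^2\Lambda_n$. Write $m=m_n$ and $N=2^n$. Join each $g\in\Lambda_n$ to the cosets $C_nh_{n,i}g$, for $0\le i<m$.

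The resulting bipartite graph is a tree. It is the Bass–Serre tree of the graph of groups with vertex groups $\{1\}$ and $C_n$, joined by $m$ edges with trivial edge groups. Elements of $\Lambda_n$ have degree $m$, and cosets have degree $Nm$.

Use the normalized indicators of cosets as an orthonormal basis of $e_n\ell^2\Lambda_n$. On this space, $P_n^*$ is $\sqrt N$ times the incidence operator from cosets to elements.

Orient the tree towards an end, so that each vertex has one parent. The incidence operator splits into two parts. The part sending a coset to its children is $\sqrt{Nm-1}$ times an isometry. The part sending a coset to its parent has norm $\sqrt{m-1}$. So on $e_n\ell^2\Lambda_n$, the operator $P_n^*$ is bounded below by
$$\sqrt N\big(\sqrt{Nm-1}-\sqrt{m-1}\big)\ge(2-\sqrt2)\sqrt{m-1}\ge\tfrac12\sqrt{m-1}.\qquad∎$$

Put $P_n^+=P_n^*(P_nP_n^*)^{-1}$, where the inverse is taken in the corner defined by $e_n$. Then
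$$P_nP_n^+=e_n,\qquad\|P_n^+\|\le2/\sqrt{m_n-1}=2^{-2n-6}.$$
The element $q_n=P_n^+P_n\in L\Lambda_n$ is the projection onto $(\ker P_n)^\perp$, and it has trace $2^{-n}$. Put $Q_0=0$ and $Q_n=q_1\vee\dots\vee q_n$.

**Lemma 6.2.** *We have $\tau(Q_n)=1-2^{-n}$. There are $T_n\in L\Gamma$ with*
$$P_jT_n=0\quad(j<n),\qquad P_nT_n=e_n,\qquad\|T_n\|\le2^{-n}/10 .$$

*Proof.* We use the standard computation for freely independent projections $p,q$ with traces $\alpha,\beta$, where $\alpha+\beta<1$ [VDN, Section 3.6]:
$$\|pq\|\le\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}<1 .$$
The projections $Q_{n-1}$ and $q_n$ are free, since $Q_{n-1}\in L(\Lambda_1*\dots*\Lambda_{n-1})$. By induction their traces are $\alpha=1-2\beta$ and $\beta=2^{-n}$. Therefore
$$1-\|Q_{n-1}q_n\|^2\ge\Big(\sqrt{(1-\alpha)(1-\beta)}-\sqrt{\alpha\beta}\Big)^2=\frac{\beta}{\big(\sqrt{2-2\beta}+\sqrt{1-2\beta}\big)^2}\ge\frac\beta6 .$$
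In particular $Q_{n-1}\wedge q_n=0$, so $\tau(Q_n)=\alpha+\beta=1-2^{-n}$.

The same estimate shows that $A_n=q_n(1-Q_{n-1})q_n$ is invertible in the corner defined by $q_n$, with $\|A_n^{-1}\|\le6\cdot2^n$. Take
$$T_n=(1-Q_{n-1})A_n^{-1}P_n^+ .$$
For $j<n$ we have $P_j(1-Q_{n-1})=0$, so $P_jT_n=0$. Also $P_nT_n=P_nA_nA_n^{-1}P_n^+=e_n$. Finally, $\|T_n\|\le6\cdot2^{-n-6}\le2^{-n}/10$. ∎

Since $Q_n$ increases to $1$, the operators $P_n$ have trivial common kernel in $\ell^2\Gamma$. By (6.1) and Lemma 2.2,
$$\beta_1^{(2)}(\Gamma)=0 .$$

### The cocycle

Let $\Gamma\curvearrowright(X,\mu)$ be a Bernoulli action. The representation on the mean-zero functions $L^2_0(X)$ is contained in a multiple of the regular representation. So $L\Gamma$ acts on $L^2_0(X)$.

Let $f_0$ be $\frac12$ times the indicator of a set of measure $\frac12$. We construct real functions $f_n\in L^2(X)$ such that $P_jf_n$ is integer-valued for all $j\le n$.

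Suppose $f_{n-1}$ is given. The fractional part $\{P_nf_{n-1}\}$ is $C_n$-invariant. Since $X$ is nonatomic and $C_n$ is finite, there is a $C_n$-invariant set $U_n$ whose measure equals the mean of this fractional part. Put
$$y_n=\{P_nf_{n-1}\}-1_{U_n}.$$
Then $y_n\in L_0^2(X)$, $|y_n|\le1$ and $e_ny_n=y_n$. Define
$$f_n=f_{n-1}-\operatorname{Re}(T_ny_n).$$
The operators $P_j$ have real coefficients. By Lemma 6.2, $P_jf_n=P_jf_{n-1}$ for $j<n$, and $P_nf_n=P_nf_{n-1}-y_n$ is integer-valued. Moreover, $\|f_n-f_{n-1}\|_2\le2^{-n}/10$.

So $f_n$ converges in $L^2$ to a function $f$ with $\|f-f_0\|_2\le1/10$, and every $P_jf$ is integer-valued. By (6.1) there is a $\mathbb T$-valued cocycle $w$ that is trivial on $B$ and satisfies $w(s)=e^{2\pi if}$ for all $s\in S$.

Since $e^{2\pi if_0}$ has mean zero,
$$\Big|\int e^{2\pi if}\,d\mu\Big|\le\frac{2\pi}{10}<1 .$$
Thus $w(s)$ is nonconstant. By Lemma 2.1, $w$ is not cohomologous to a character. ∎

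## 7. Countable targets: proof of Theorem C

We return to the groups $F$, $J$ and $\Gamma_k$ of Section 3. The Betti number was computed in Proposition 3.2.

Write $H$ for Shannon entropy. We use Bowen's theorem that the $f$-invariant is nonnegative on factors of Bernoulli shifts [Bo, Corollary 1.8]; see also [BGH, Theorem 1]. The form we need is the following. For a Bernoulli action of a free group with basis $s_1,\dots,s_r$, every finite measurable partition $\mathcal P$ satisfies
$$\sum_{l=1}^rH(\mathcal P\vee s_l\mathcal P)\ge(2r-1)H(\mathcal P). \tag{7.1}$$

**Lemma 7.1.** *Let $\mathcal A_1,\dots,\mathcal A_k$ be finite partitions of a Bernoulli $F$-space. With $p_{i,j}$ as in (3.1), the partition $\mathcal P=\bigvee_{i,j}p_{i,j}\mathcal A_i$ satisfies*
$$H(\mathcal P)\ge2\sum_iH(\mathcal A_i).$$

*Proof.* For $j=1,2$ put $s_{i,j}=p_{i,j}p_{i,0}^{-1}$. These are the elements $g_ia_ig_i^{-1}$ and $g_ia_i^2b_ig_i^{-1}$. They form a free basis of $F$, because $g_i$ involves only generators of index less than $i$.

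Both $\mathcal P$ and $s_{i,j}\mathcal P$ refine $p_{i,j}\mathcal A_i$. Hence
$$H(\mathcal P\vee s_{i,j}\mathcal P)\le2H(\mathcal P)-H(\mathcal A_i).$$
Sum over these $2k$ generators and apply (7.1). ∎

### Cocycle superrigidity

Let $X=X_0^{\Gamma_k}$ be a Bernoulli space, and let $w$ be a cocycle with values in a countable group.

The restriction of the action to $B=J\times\mathbb Z$ is again Bernoulli. The group $B$ is the product of a nonamenable group and an infinite group. By Popa's theorem [P2], after replacing $w$ with a cohomologous cocycle we may assume that $w(g)$ is constant for every $g\in B$. It remains to show that the functions $u_i=w(a_i)$ are constant.

Expand the constant $w(W)$ by the cocycle identity. It is a product of the $3k$ functions $\sigma_{p_{i,j}}(u_i)$, each occurring once, and of the constants $w(b_i)$. Consequently:

> (∗) The value of any one of these $3k$ functions is determined by the values of the others.

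Consider the Bernoulli space $\Omega=(X_0\times X_0\times[0,1])^{\Gamma_k}$, with points $(x,x',\omega)$. For $0<\theta<1$ define $x^\theta\in X$ by
$$x^\theta(g)=\begin{cases}x'(g)&\text{if }\omega(g)<\theta,\\ x(g)&\text{otherwise.}\end{cases}$$
Both $x$ and $x^\theta$ define equivariant measure preserving maps $\Omega\to X$.

Let $D_i=\{u_i(x)\ne u_i(x^\theta)\}\subset\Omega$. Write $\varepsilon_i$ for its measure, and put $\varepsilon=\sum_i\varepsilon_i$. Approximating each $u_i$ by functions of finitely many coordinates shows that $\varepsilon\to0$ as $\theta\to0$.

By (∗), almost every point in the union of the $3k$ sets $p_{i,j}D_i$ belongs to at least two of them. So this union has measure at most $3\varepsilon/2$.

Apply Lemma 7.1 with $\mathcal A_i=\{D_i,\Omega\setminus D_i\}$. The complement of the union is a single atom of $\mathcal P$, and there are fewer than $2^{3k}$ other atoms. Let $H_2$ denote the binary entropy function. If $0<\varepsilon\le1/3$, we obtain
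$$2\varepsilon\log\frac1\varepsilon\ \le\ 2\sum_iH(\mathcal A_i)\ \le\ H(\mathcal P)\ \le\ H_2\Big(\frac{3\varepsilon}2\Big)+\frac{9k\varepsilon}2\log2 .$$
The right side equals $\frac32\varepsilon\log(1/\varepsilon)+O_k(\varepsilon)$. So this inequality fails for all sufficiently small positive $\varepsilon$. It follows that $\varepsilon=0$ for all sufficiently small $\theta>0$.

Fix such a $\theta$. The indicator of each level set of $u_i$ is then fixed by the operator
$$f\mapsto\mathbb E\big[f(x^\theta)\mid x\big].$$
This operator is a tensor product of copies of $(1-\theta)I+\theta\,\mathbb E$, so its norm on $L_0^2(X)$ is at most $1-\theta$. Its only fixed vectors are the constants. Thus every $u_i$ is constant, and $w$ is a homomorphism.

### OE-superrigidity and W\*-superrigidity

Consider a free weakly mixing action of a group with no nontrivial finite normal subgroup. If it is cocycle superrigid for countable targets, then it is OE-superrigid [P1, Section 5]. This applies here because $\Gamma_k$ is torsion-free.

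For W\*-superrigidity we use Ioana's theorem [I1, Theorem 1.1]. Let $\Gamma=G_1*_JG_2$ with $[G_1:J]\ge2$ and $[G_2:J]\ge3$, and suppose that some finite intersection of conjugates of $J$ is finite. Then for every free ergodic p.m.p. action, $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy.

In our case $J$ has infinite index in $J\times\mathbb Z$. The abelianization shows that $J\ne F$. Since $\operatorname{rank}J\le\operatorname{rank}F$, Schreier's formula gives $[F:J]=\infty$. By M. Hall's theorem, $F$ has a finite-index subgroup of the form $J*L$, and necessarily $L\ne\{1\}$. For any $g\in L\setminus\{1\}$ we have $J\cap gJg^{-1}=\{1\}$. So Ioana's theorem applies.

Uniqueness of the Cartan subalgebra turns any isomorphism of crossed products into an orbit equivalence [FM]. OE-superrigidity now gives W\*-superrigidity. ∎
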